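# UPPER BOUNDS FOR THE BETTI NUMBERS OF A GIVEN HILBERT FUNCTION OVER A COMPLETE INTERSECTION

Claude

*Autonomous unpublished manuscript*

Let $S:=\Bbbk[x_1,\dots,x_n]$ be a standard graded polynomial ring over a field of any characteristic. Let $f_1,\dots,f_c$ ($0\le c\le n$) be a regular sequence of forms of degrees $2\le a_1\le\dots\le a_c$. For $0\le r\le c$ put
$$R_r:=S/(f_1,\dots,f_r),\qquad P_r:=(x_1^{a_1},\dots,x_r^{a_r}),\qquad Q_r:=S/P_r,\qquad P:=P_c .$$
A finitely generated graded module $E$ over a graded quotient $R$ of $S$ has a minimal free resolution, in general infinite. Its Betti numbers are
$$\beta^R_{q,d}(E):=\dim_\Bbbk \operatorname{Tor}^R_q(E,\Bbbk)_d .$$

Bigatti [B] and Hulett [H] proved in characteristic 0 that the lex-segment ideal has the largest Betti numbers over $S$ for its Hilbert function. Pardue [P] extended this to every characteristic and to modules.

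For an ideal $I\supseteq(f_1,\dots,f_c)$ the candidate extremal ideal is the lex-plus-powers ideal $I^{\bf L}$, the sum of $P$ and a lex-segment ideal with the Hilbert function of $I$. When $f_i=x_i^{a_i}$, it exists by Clements–Lindström [C-L] and is extremal over $S$ by Mermin–Murai [M-M]. In characteristic 0 it is also extremal over $Q_c$ by Murai–Peeva [M-P], as conjectured in [G-H-P]. For other regular sequences, Caviglia–Sammartano [C-S] proved extremality over $S$ for rapidly growing degrees, and the recent preprints [O1], [O2] prove existence and extremality over $S$ for all degrees. Both results assume characteristic 0.

In this paper we bound the resolutions over the complete intersection itself. We prove that, over every field and for every regular sequence,
$$\beta^{R_r}_{q,d}(S/I)\le\beta^{Q_r}_{q,d}(S/I^{\bf L})\qquad\text{for all } q,\ d \text{ and } 0\le r\le c,$$
and that the same holds for every quotient $N'/N$ of two graded submodules of a free module $F$ with $(f_1,\dots,f_c)F\subseteq N$ (Theorem 6.1). The bounds are sharp. The results above are cases of this theorem with $r=0$ or $f_i=x_i^{a_i}$. For pure powers the base ring can be arbitrary: if $P\subseteq J\subseteq I$, then
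$$\beta^{S/J}_{q,d}(S/I)\le\beta^{S/J^{\bf L}}_{q,d}(S/I^{\bf L})\qquad\text{(Theorem 6.2).}$$

Section 1 collects the operations which do not decrease Betti numbers.

Section 2 settles the monomial case. The method is Pardue's, with a binomial deformation like the gap filling of [M-P]. The point is that this deformation amounts to changing a regular hyperplane section.

Sections 3 and 4 construct commuting linear forms with coefficients in a division algebra (Theorem 4.3). Over $\mathbb C$, with $c=n$, this theorem is due to [O1], as is the idea of using such forms. We need it in every characteristic and give a complete proof.

Section 5 reduces to the monomial case, extending the filtered Koszul argument of [O2] to Tate's complex.

Section 6 gives the bounds.

## 1. Some remarks on monomial submodules.

**Notations.** Extending scalars, we assume that $\Bbbk$ is algebraically closed. We put $a_i=\infty$ for $i>c$. Let $F=\bigoplus S{\bf e}_k$ be a graded free module of finite rank with $\deg{\bf e}_1\le\deg{\bf e}_2\le\cdots$. For monomials of the same degree, $u{\bf e}_k>v{\bf e}_l$ means that $k<l$, or that $k=l$ and $u>v$ lexicographically. Initial submodules $\operatorname{in}N$ refer to this order.

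**Definition.** A monomial submodule containing $PF$ is **lex-plus-powers** if in each degree its monomials outside $PF$ are the greatest monomials outside $PF$. It is determined by its Hilbert function. The one with the Hilbert function of $N$, if it exists, is denoted by $N^{\bf L}$.

**Definition.** A **triple** $\mathcal T=(J,N,N')$ consists of a proper homogeneous ideal and graded submodules with $JF\subseteq N\subseteq N'\subseteq F$. Its Betti numbers are $\beta^{S/J}_{q,d}(N'/N)$. We write $\mathcal T\preceq\mathcal T_1$ if corresponding members have equal Hilbert functions and no Betti number of $\mathcal T$ exceeds that of $\mathcal T_1$.

**Lemma 1.1.**

i) $\mathcal T\preceq\operatorname{in}\mathcal T$.

ii) Let $(J,N,N')$ be a triple over $S[\eta]=S[\eta_1,\dots,\eta_p]$, with $\deg\eta_i=1$, and let $\ell_i\in S_1$. Suppose that the $\eta_i-\ell_i$ are a regular sequence on $S[\eta]/J$, $F[\eta]/N$ and $F[\eta]/N'$. Then $\eta_i\mapsto\ell_i$ gives a triple with the same Betti numbers, whose Hilbert functions do not depend on the $\ell_i$.

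*Proof.* i) Choose weights realizing the three initial modules. For the resulting filtrations $\operatorname{gr}(S/J)=S/\operatorname{in}J$ and $\operatorname{gr}(N'/N)=\operatorname{in}N'/\operatorname{in}N$. A free resolution of the associated graded module lifts.

ii) The sequence is also regular on $N'/N$, the kernel of $F[\eta]/N\to F[\eta]/N'$. So a minimal resolution specializes to a minimal resolution. ∎

**Definition.** A graded $\Bbbk$-linear map $g:F\to F$ is **triangular** if it sends each monomial to a nonzero multiple of itself plus greater monomials. For a monomial submodule $M$, let $h_d(M)$ be the sum of the positions of the monomials of $M_d$ in the increasing list of the monomials of $F_d$.

**Lemma 1.2.** If $g$ is triangular, then $h_d(\operatorname{in}gM)\ge h_d(M)$, with equality only if $gM_d=M_d$.

*Proof.* The Plücker coordinate of $gM_d$ indexed by $M_d$ is nonzero, and every other nonzero coordinate has a larger sum of positions. The initial space indexes the one with the largest sum. ∎

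**Lemma 1.3.** (Distractions, see [P], [B-C-R].) Let $\ell_{i,s}\in S_1$ be such that $\ell_{1,s_1},\dots,\ell_{n,s_n}$ is always a basis of $S_1$. Define a linear map by
$$\mathcal D(x^\alpha{\bf e}_k):=\prod_i\prod_{s\le\alpha_i}\ell_{i,s}\,{\bf e}_k .$$
Then $\mathcal T\preceq\mathcal D\mathcal T$ for every monomial triple $\mathcal T$.

*Proof.* For a monomial $m$ we have $S_1\mathcal D(m)=\mathcal D(S_1m)$. So $\mathcal D$ is bijective and takes monomial submodules to submodules.

Polarize the three members with the same new variables $\eta_{i,s}$. The substitution $\eta_{i,s}\mapsto x_i$ is regular and gives $\mathcal T$. The substitution $\eta_{i,s}\mapsto\ell_{i,s}$ gives $\mathcal D\mathcal T$, which has the same Hilbert functions, so it is regular too. Apply Lemma 1.1.ii. ∎

## 2. Comparisons between lex-plus-powers and monomial submodules.

**Theorem 2.1.** Let $\mathcal T=(J,N,N')$ be a monomial triple with $PF\subseteq N$. Then the lex-plus-powers submodules below exist, and:

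i) if $J=P_r$, then $\mathcal T\preceq(P_r,N^{\bf L},N'^{\bf L})$;

ii) if $F=S$ and $P\subseteq J$, then $\mathcal T\preceq(J^{\bf L},N^{\bf L},N'^{\bf L})$.

*Proof.* Call $N$, $N'$, and in ii) also $J$, the *active* members. A *shift* is a pair $u{\bf e}_k>v{\bf e}_l$ of monomials of equal degree with $\gcd(u,v)=1$. It *fails* if, for some active $M$ and some monomial $w$,
$$wv{\bf e}_l\in M\setminus PF,\qquad wu{\bf e}_k\notin M .$$
If no shift fails, all active members are lex-plus-powers.

Otherwise choose a failure with $\deg v$ minimal. We construct a monomial triple $\mathcal T_1\succeq\mathcal T$ satisfying the same hypotheses, in which no $h_d$ of an active member has decreased and one has increased. This suffices, because only finitely many monomial submodules have a given Hilbert function (see [Ma]).

*Case 1: $v=1$.* Then $k<l$. The automorphism $g:{\bf e}_l\mapsto{\bf e}_l+u{\bf e}_k$ is triangular, preserves $P_rF$ and $PF$, and does not preserve $M$. Take $\mathcal T_1=(J,\operatorname{in}gN,\operatorname{in}gN')$.

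*Case 2: $k=l$ and $\deg v=1$.* Write $u=x=x_i$ and $v=y=x_p$, with $i<p$. Let $\alpha,\beta$ be the exponents of $x,y$ in $wv$, so that $1\le\beta<a_p$. Let $b=a_p$ if this is finite. Otherwise let $b$ be an integer greater than $\beta$ and than all the finite $a_j$.

Choose distinct $s_1,\dots,s_b\in\Bbbk$, and let $\rho_1,\dots,\rho_b$ be the roots of $\prod_j(X-s_j)-1$. Extend both sequences by repeating their last terms. No $\rho_j$ equals an $s_{j'}$. So the forms $x-\rho_jy$ for $x$, and $x-s_jy$ for $y$, define a distraction $\mathcal D$ which leaves the other variables alone.

If $a_i<\infty$, then $\mathcal D(x^{a_i})$ has initial monomial $x^{a_i}$. If $a_p<\infty$, it also divides $\mathcal D(y^b)-y^b$. Hence $\operatorname{in}\mathcal DP_j=P_j$ for all $j\le c$.

Let $\mathcal N$ be the linear map which replaces the factor $x^\gamma$ of a monomial by $\prod_{j\le\gamma}(x-\rho_jy)$. It preserves initial terms. By Newton interpolation $\mathcal D=\mathcal Ng$ with $g$ triangular. The coefficient of $wu{\bf e}_k$ in $g(wv{\bf e}_k)$ is the divided difference of $\prod_{j\le\beta}(X-s_j)$ at $\rho_{\alpha+1},\rho_{\alpha+2}$.

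Since $b>\beta$, the products of $\beta$ distinct factors $X-s_j$ span the polynomials of degree at most $\beta$. So we can number the $s_j$ to make this coefficient nonzero. Then $gM\ne M$, and we take $\mathcal T_1=\operatorname{in}\mathcal D\mathcal T$.

*Case 3: $k<l$ and $\deg v\ge1$, or $k=l$ and $\deg v\geq2$.* We have $\deg u\ge\deg v$. Let $x_j$ be the last variable dividing $u$. Define a linear map $D:F\to F$ of degree $-1$ by
$$D(m{\bf e}_l):=\frac{m\,u}{v\,x_j}\,{\bf e}_k$$
if $m$ and $wv$ have the same exponent in every variable dividing $v$, and by $D=0$ on all other monomials. It has three properties.

(a) $D(P_iF)\subseteq P_iF$ for all $i\le c$. Indeed $wv\notin P$, so such an $m$ can lie in $P_i$ only because of a variable not dividing $v$.

(b) $D^2=0$ and $Dx_iD=0$ for all $i$. This is clear if $k<l$. If $k=l$, then $D$ lowers the total exponent of the variables dividing $v$ by at least 2.

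(c) $[x_i,D]$ maps every active member into itself, and it is zero if $x_i\nmid v$. The last assertion is clear, so let $x_i\mid v$. A monomial not killed by $[x_i,D]$ has the form $w'(v/x_i){\bf e}_l$ and is sent to $\pm w'(u/x_j){\bf e}_k$. If the former lies in $PF$, so does the latter, as in (a). Otherwise use that $(u/x_j){\bf e}_k>(v/x_i){\bf e}_l$ is a shift, which does not fail by minimality.

Let $\eta$ be a new variable. By (b), $1+\eta D$ is a graded bijection of $F[\eta]$ with inverse $1-\eta D$, and
$$(1-\eta D)\,x_i\,(1+\eta D)=x_i+\eta[x_i,D].$$
So by (c), $(1+\eta D)M'[\eta]$ is an $S[\eta]$-submodule for every active $M'$. These submodules, together with $P_r[\eta]$ in i), form a triple by (a).

The bijection is $\Bbbk[x_j,\eta]$-linear. Hence each of $\eta$ and $\eta-x_j$ is regular on the three quotients. Setting $\eta=0$ gives $\mathcal T$. Setting $\eta=x_j$ applies the triangular map $g=1+x_jD$ to the active members. By Lemma 1.1.ii the two triples have the same Betti numbers. Since $g$ preserves $PF$ and $gM\neq M$, we take for $\mathcal T_1$ the initial triple of the second one. ∎

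## 3. Some remarks on division algebras.

**Notations.** All fields contain $\Bbbk$. A division algebra over $K$ is finite-dimensional with center $K$. If $L/K$ is cyclic of degree $\delta$ with generator $\sigma$, and $b\in K^*$, then $(L,\sigma,b)$ is the cyclic algebra $\bigoplus_{i<\delta}LX^i$ with $Xz=\sigma(z)X$ and $X^\delta=b$. The norm of $L/K$ is written $\operatorname{Nm}$. Polynomial variables are central.

**Lemma 3.1.** Let $\Delta$ be a division algebra over $K$. Let $L/K$ be purely transcendental, with an automorphism $\sigma$ of finite order, and let $b$ be an indeterminate. Then $\Delta\otimes_K(L(b),\sigma,b)$ is a division algebra over $L^\sigma(b)$.

*Proof.* It is a central localization of the skew polynomial ring $(\Delta\otimes_KL)[X;\sigma]$, which is a domain. ∎

The next result extracts a root of a binary form in such a way that its equation follows from linear and quadratic relations.

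**Proposition 3.2.** Let $D=(L,\sigma,b)$ have degree $\delta\ge2$ over $K$, and let $\Delta\otimes_KD$ be a division algebra over $K$. Let $\theta\in L$ have distinct conjugates $\theta_1,\dots,\theta_\delta$, and put $\ell_j:=u+\theta_jv$ and $\mathcal A:=\{\alpha\in\mathbb N^\delta:|\alpha|=\delta\}$. Then there are:

- a field $K'\supseteq K$ and a central simple $K'$-algebra $D'$ such that $\Delta\otimes_KD'$ is a division algebra;
- a linear form $w\in D'[u,v]$ with $w^\delta=b\,\ell_1\cdots\ell_\delta$;
- commuting linear forms $y_\alpha\in(D'\otimes_KL)[u,v]$, $\alpha\in\mathcal A$, permuted by $\Gamma=\operatorname{Gal}(L/K)$ through its action on the $\theta_j$,

such that, with $\sim$ denoting equality up to a unit of $K'\otimes_KL$,
$$y_{(0,..,\delta,..,0)}\sim\ell_j,\qquad y_{(1,\dots,1)}\sim w,\qquad y_\alpha y_\beta\sim y_{\alpha'}y_{\beta'}\ \text{ if }\alpha+\beta=\alpha'+\beta'. \tag{1}$$
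In the first relation $\delta$ is in position $j$.

*Proof. Step 1: the Picard scheme.* The plane curve $C:w^\delta=b\ell_1\cdots\ell_\delta$ is geometrically integral by Eisenstein's criterion. The points $p_j:\ell_j=w=0$ are smooth. We have $\operatorname{div}w=H:=\sum p_j$ and $\operatorname{div}\ell_j=\delta p_j$.

Let $\mathcal J$ be the Picard scheme of the line bundles $\mathcal L$ on $C$ with $\chi(\mathcal L(-1))=0$. It is smooth and geometrically irreducible [B-L-R, Chapters 8, 9]. On the open set where $\mathcal L(-1)$ has no cohomology, the direct image of $\mathcal L$ under $(u:v)$ is trivial of rank $\delta$. So there
$$\bigoplus_i H^0(\mathcal L(i))=H^0(\mathcal L)[u,v].$$
The algebras $\operatorname{End}H^0(\mathcal L)$ do not depend on the choice of a Poincaré bundle. They therefore form an Azumaya algebra on this open set, defined over $K$. Let $D_{\mathcal J}$ be its generic fiber.

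The form $(u+\theta v)X\in D[u,v]$ has $\delta$-th power $b\ell_1\cdots\ell_\delta$. Over $L$ it is a weighted cyclic shift, with at most one zero weight at each $(u:v)$. So it has a cyclic vector at every point, and it defines a line bundle on $C_L$ with Galois-invariant class. This is a $K$-point of our open set with fiber $D$.

Tensor the stalk of the Azumaya algebra at this point with $\Delta$, and filter by the powers of the maximal ideal. The associated graded ring is a polynomial ring over $\Delta\otimes D$, hence a domain. Thus $\Delta\otimes_KD_{\mathcal J}$ is a division algebra.

*Step 2: translations.* For $\nu\in\mathbb Z^{\mathcal A}$ consider the degree zero divisor
$$Z_\nu:=\sum_\alpha\nu_\alpha\Big(H-\sum_j\alpha_jp_j\Big).$$
Let $B_\nu$ be the space of rational sections on $\mathcal J_L$ of the bundle with fibers $\operatorname{Hom}(H^0(\mathcal L(Z_\nu)),H^0(\mathcal L))$. The product
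$$(\varphi\psi)(\mathcal L):=\varphi(\mathcal L)\circ\psi(\mathcal L(Z_\nu))\qquad(\varphi\in B_\nu)$$
makes $\bigoplus_\nu B_\nu$ a graded $L$-algebra on which $\Gamma$ acts semilinearly. We have $B_0=D_{\mathcal J}\otimes_KL$, and every $B_\nu$ contains a unit. If $Z_\nu$ is the divisor of a rational function, multiplication by that function is a central unit in $B_\nu$. In particular this applies to every $\delta Z_\nu$.

View $\alpha\in\mathcal A$ as a basis vector of $\mathbb Z^{\mathcal A}$. Multiplication by $w$ maps $H^0(\mathcal L(Z_\alpha))$ to $H^0(\mathcal L(1))$ and defines a linear form $y_\alpha\in B_\alpha u+B_\alpha v$. In the same way it defines $w\in D_{\mathcal J}[u,v]$.

The product $y_\alpha y_\beta$ is multiplication by $w^2$ on $H^0(\mathcal L(Z_\alpha+Z_\beta))$. So the $y_\alpha$ commute. The relations (1) hold up to the central units just described, given by the functions $w/\ell_j$, $1$ and $1$ respectively.

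*Step 3: there are no zero divisors.* Put $\Lambda:=\bigoplus_{\nu\in\mathbb N^{\mathcal A}}B_\nu$ and $\Lambda':=\Delta\otimes_K\Lambda^\Gamma$, graded by $|\nu|$. By Step 1, $\Lambda'_0$ is a division ring. The Hilbert series of $\Lambda'$ over it is $(1-T)^{-|\mathcal A|}$.

The ring $\Lambda'\otimes_KL=\Delta\otimes_K\Lambda$ is an iterated skew polynomial ring over a simple Artinian ring. So it is Noetherian of finite global dimension [M-R, 1.2.9, 7.5.3]. It follows that every finitely generated graded left $\Lambda'$-module has a finite minimal free resolution. Its Hilbert series is then $p(T)(1-T)^{-|\mathcal A|}$ with $p(1)\in\mathbb Z$. Call $p(1)$ its rank.

Let $z\in\Lambda'$ be homogeneous and nonzero. Multiplying $z$ by one unit from each $B_\nu$ gives elements with distinct leading multidegrees. Hence $\Lambda'z$ has positive rank, and so has every nonzero graded left ideal. The ranks of $\Lambda'z$ and of the left annihilator of $z$ are integers with sum 1, so the annihilator is zero. Thus $\Lambda'$ is a domain.

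Finally, the translations by the $Z_\nu$ form a finite group, and each $B_{\delta\nu}$ contains a central unit. So $\Lambda$ and $\Lambda^\Gamma$ are finite over their centers. Take for $D'$ the central localization of $\Lambda^\Gamma$. ∎

**Notations.** For a graded Noetherian algebra $B$ over a field $\kappa$, let $G(B)$ be the Grothendieck group of finitely generated graded left modules. It is a $\mathbb Z[T^{\pm1}]$-module by degree shift. Put $h:=1-T$.

The map $G(B)\to G(B[z])$ is onto. Indeed, let the finite graded $B$-module $E_0$ generate $E$, and put $E_p=\sum_{i\le p}z^iE_0$. For large $p$ there is an exact sequence
$$0\to E_{p-1}[z](-\deg z)\to E_p[z]\to E\to0.$$

For $g'\in B$ central of degree $a$, and $g\in\kappa[z_1,\dots,z_p]$ of degree $a$, define
$$\operatorname{res}:G(B)\to G(B/g'),\qquad [E]\mapsto[E/g'E]-T^a[0:_Eg'],$$
$$\iota:G(B[z]/(g+g'))\to G(B/g'),\qquad[E]\mapsto\sum_q(-1)^q[\operatorname{Tor}_q^{\kappa[z]}(E,\kappa)].$$
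Both are given by Koszul complexes, so $\iota$ maps the image of res into the image of res.

**Lemma 3.3.** Let $\deg x=\deg y=1$ and $\deg\varepsilon=0$. Let $g=\sum_{k\ge j}g_k(\varepsilon)x^{a-k}y^k$, where $0<j<a$ and $g_j$ has a simple zero at $0$. Then the image of $\iota$ lies in $\operatorname{im}(\operatorname{res})+hG(B/g')$.

*Proof.* The substitution
$$(\varepsilon,x,y)\mapsto(\tau^a\varepsilon,\ \tau^{-1-2j}x,\ \tau^{2a-1-2j}y)$$
multiplies $\varepsilon^ix^{a-k}y^k$ by $\tau^{a(i-1+2k-2j)}$. So it gives a family over $\kappa[\tau]$ equal to $g$ at $\tau=1$ and to $\bar g=\lambda\varepsilon x^{a-j}y^j$, $\lambda\ne0$, at $\tau=0$.

Any module extends to a $\tau$-torsion-free module on this family. Applying $\iota$ gives a class in $G((B/g')[\tau])$. It comes from $G(B/g')$, so its specializations at $0$ and $1$ agree. Thus we may assume $g=\bar g$.

After inverting $xy$ we can solve for $\varepsilon$, and the ring becomes $B[x^{\pm1},y^{\pm1}]$, whose Grothendieck group comes from $G(B)$. By the localization sequence, our group is generated by the image of res and by modules killed by $x$ or by $y$. On the latter, the Koszul complex of that variable contributes a factor $h$. ∎

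**Definition.** Let $B$ be a commutative graded $K$-algebra, and $U$ a finite-dimensional $K$-space with a linear map to $B_1$. Let $V\subseteq B_a$ be spanned by the products $u^{a-k}v^k$ with $u,v\in U$. The pair $(U,B)$ is **nondegenerate** in degree $a$ if the following holds. For every algebraically closed $\Omega\supseteq K$ and every nonzero $\varphi\in V^*\otimes\Omega$, there are $u,v\in U\otimes\Omega$ such that the sequence $\varphi(u^{a-k}v^k)$, $0\le k\le a$, is not of the form $\lambda^{a-k}\mu^k$.

A form $\sum_kc_k(\varepsilon)u^{a-k}v^k$ with $c_k\in K[\varepsilon]$ has **type $j$** if $c_j$ has a simple zero at $0$.

**Proposition 3.4.** Let $(U,B)$ be nondegenerate in degree $a$, and let $m=\dim V$. Let $\Phi_i(\varepsilon_i;u_i,v_i)$, $1\le i\le\rho$, be forms in separate variables. Suppose that each type $j=1,\dots,a-1$ occurs sufficiently often, in terms of $a$ and $m$ only. Let $Y\subseteq(U\times U)^\rho$ be defined over $K(\varepsilon_1,\dots,\varepsilon_\rho)$ by the equation $\sum\Phi_i=0$ in $V$.

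Then $Y$ is irreducible, and every division algebra $\Delta$ over $K$ remains a division algebra over the function field of $Y$.

*Proof.* We may assume $m\geq1$. Let $Y_0$ be an irreducible component of $Y$, with its reduced structure. Over its function field, $\Delta$ becomes a ring of $\mu\times\mu$ matrices over a division algebra. A minimal left ideal spreads out to a graded $\Delta\otimes\mathcal O(Y_0)$-module of multiplicity $\deg Y_0/\mu$, dimensions being taken over $\Delta\otimes K(\varepsilon)$.

Extend it to a finitely generated graded $\Delta[\varepsilon,u,v]$-module $E$ killed by the $m$ equations. Here $u,v$ stand for the coordinates of all the $u_i,v_i$. Its class is $p(T)$ times the class of the ring, and Hilbert series show that
$$p=h^{\operatorname{codim}Y_0}\,p_1,\qquad p_1(1)=\deg Y_0/\mu .$$

Divide the forms into $m$ groups, each containing at least $\nu$ forms of every type. We claim that
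$$(a!)^m\,p\in\big((1-T^a)^m,\ h^\nu\big)\subseteq\mathbb Z[T^{\pm1}]. \tag{2}$$

Let $\Pi\cong\mathbb P^{m-1}$ be the space of nonzero functionals $\varphi$ on $V$ up to scalars. For $0\le s\le m$ consider the coherent graded modules over $\Delta\otimes\mathcal O_\Pi[\text{variables of the first $s$ groups}]$ which are killed by $\varphi(\text{sum of the forms in these groups})$. Let $\bar G_s$ be their Grothendieck group modulo $h^\nu$ and modulo the image of res. Here res is defined as before, with the twist by $\mathcal O_\Pi(-1)$. We have maps $\iota:\bar G_s\to\bar G_{s-1}$.

Consider a module supported on an integral subvariety $Z\subseteq\Pi$, with generic point $\varphi$ and function field $\kappa$. The condition on $u,v$ in the definition of nondegeneracy is open, so it holds for a pair defined over $\kappa$. After an extension $\kappa'/\kappa$ of degree at most $a$ and a change of basis of $\langle u,v\rangle$, we have $\varphi(u^a)=0$. The least $j$ with $\varphi(u^{a-j}v^j)\ne0$ then satisfies $0<j<a$.

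For a form $\Phi_i$ of type $j$, compute $\iota$ by first restricting to $u_i=xu$, $v_i=yv$. Lemma 3.3 then applies. Doing this for $\nu$ forms of group $s$, we see that over $\kappa'$ the image of our class lies in $\operatorname{im}(\operatorname{res})+h^\nu G$. Restriction of scalars to $\kappa$ multiplies the class by $[\kappa':\kappa]$. By the localization sequence, $a!\,\iota$ therefore sends our class to a combination of classes supported on proper closed subsets of $Z$.

Since $\dim\Pi=m-1$, it follows that $(a!)^m\iota^m=0$. Apply this to $\mathcal O_\Pi\otimes E$, whose image under $\iota^m$ is $p\cdot[\Delta\otimes\mathcal O_\Pi]$. Hilbert polynomials on $\Pi$ give a map
$$\bar G_0\to\mathbb Z[\xi,T^{\pm1}]\big/\big((1-\xi)^m,\ 1-\xi T^a,\ h^\nu\big),$$
where $\xi$ corresponds to $\mathcal O_\Pi(-1)$. This proves (2).

Take $\nu\ge m$. By (2), $h^m$ divides $p$. So every component has codimension $m$, and $Y$ is a complete intersection of degree $a^m$. With $\psi=1+T+\dots+T^{a-1}$ we get
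$$(a!)^mp_1\in(\psi^m,h^{\nu-m}).$$

Let $\ell$ be a prime dividing $a$, and $O$ the completion of $\mathbb Z[T]/(\psi^m)$ at $(\ell,h)$. It is a finite free $\mathbb Z_\ell$-module in which the powers of $h$ tend to zero. So $p_1\in a^mO$ once $\nu$ is large in terms of $a$ and $m$. Apply the map $O\to\mathbb Z_\ell/a^m$, $T\mapsto1$, for every such $\ell$. We find that $a^m$ divides $\deg Y_0/\mu$. Since $\deg Y_0\le a^m$, we have $\mu=1$, and $Y_0$ is the only component. ∎

## 4. Commuting linear forms in any characteristic.

**Definition.** Let $\Delta$ be a division algebra over $K$. Let $U$ be a $K$-space of commuting linear forms in $\Delta[x_1,\dots,x_n]$ which contains the $x_i$. Let $A(U)$ be the quotient of $\operatorname{Sym}_KU$ by the ideal generated by the *quadrics* which vanish in $\Delta[x]$. We call $(K,\Delta,U)$ a **frame** if $A(U)$ is finite over its subring $K[x]$.

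For example, $(\Bbbk,\Bbbk,S_1)$ is a frame.

Given a frame, elements $u,v\in U$, and $D,\theta$ as in Proposition 3.2, we can **adjoin a root**. Substitute $u,v$ into the $y_\alpha$. The span of $U$ and the $y_\alpha$ is Galois-stable, so it descends to a $K'$-space $U'$ of commuting forms in $(\Delta\otimes_KD')[x]$.

**Lemma 4.1.**

i) $A(U')$ is finite over $A(U)\otimes K'$, so we obtain a frame.

ii) $w^\delta=b\operatorname{Nm}(u+\theta v)$ in $A(U')$.

iii) Over an algebraic closure, for $j\ne j'$, the $y_\alpha$ with $\alpha$ supported on $\{j,j'\}$ can be rescaled to a *string* $y_0=\ell_j,y_1,\dots,y_\delta=\ell_{j'}$. This means that in $A(U')$ a product of its terms depends only on the number of factors and the sum of their indices.

*Proof.* The ideal of a Veronese variety is generated by quadratic binomials. So the relations (1), which hold in $A(U')\otimes L$, imply $y_\alpha^\delta\sim\prod\ell_j^{\alpha_j}$. This gives i), and gives ii) up to a constant. The constant is the right one, because the same relations hold when $u,v$ are indeterminates.

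For iii), work with indeterminates $u,v$, so that the $y_\alpha$ are nonzerodivisors. Rescale to get the stated endpoints and $y_{s-1}y_{s+1}=y_s^2$. The other quadratic relations of a string follow by cancellation. ∎

If $\Delta\otimes D_1\otimes\dots\otimes D_p$ is a division algebra, we can adjoin roots for the cyclic algebras $D_1,\dots,D_p$ in turn. At each step we apply Proposition 3.2 with the remaining $D_i$ included in $\Delta$. Extensions of scalars are omitted from the notation below.

**Lemma 4.2.** Let $(K,\Delta,U)$ be a frame and $a\ge2$. Let $\mathfrak b\subseteq A(U)$ be a homogeneous ideal of finite colength generated in degrees at most $a$. By extending scalars and adjoining roots we can reach a frame $U^+$ with a subspace $U_*$ such that:

i) the span in $A(U^+)$ of the $u^{a-k}v^k$ with $u,v\in U_*$ contains the image of $A(U)_a$;

ii) $(U_*,A(U^+)/\mathfrak b)$ is nondegenerate in degree $a$.

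*Proof.* Let $\delta=2\,a!$. By Lemma 3.1, with $L=K(\theta_1,\dots,\theta_\delta)$ and $\sigma$ a cyclic permutation, we can adjoin a root of degree $\delta$ for any pair $u,v$.

We build $U=U_1\subseteq\dots\subseteq U_a=U_*$. The space $U_k$ is spanned by $U_{k-1}$ and all the strings of finitely many roots adjoined for pairs in $U_{k-1}$; it is Galois-stable. The pairs $(u+\theta_1v,u+\theta_2v)$ are Zariski dense. So we can arrange that the products $y_0^{k-1}y_\delta$ span the same subspace of $\operatorname{Sym}^kU_{k-1}$ as all the $u^{k-1}v$.

Work over an algebraically closed field. Let $\mathfrak a\subseteq\operatorname{Sym}U_*$ be generated by the elements
$$y_{\delta/k}^k-y_0^{k-1}y_\delta,$$
for $2\le k\le a$ and the strings added in $U_k$. It maps to zero in $A(U^+)$. By induction on $k$,
$$\operatorname{Sym}^kU\subseteq\langle y^k:y\in U_k\rangle+\mathfrak a. \tag{3}$$
This proves i).

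For ii), let $\varphi\ne0$ violate the condition. Then on every plane in $U_*$, $\varphi$ is evaluation at a point of the dual plane. So we can choose $u_0$ with $\varphi(u_0^a)=1$. Put $\lambda(v):=\varphi(u_0^{a-1}v)$. Then $\varphi(v^a)=\lambda(v)^a$ for all $v$. On any plane the evaluation point therefore differs from $\lambda$ by an $a$-th root of unity. Hence
$$\varphi(u^{a-k}v^k)=\lambda(u)^{a-k}\lambda(v)^k\qquad(u,v\in U_*).$$

For a string put $\lambda_s=\lambda(y_s)$. Then $\lambda_s^{a-k}\lambda_{s'}^k$ depends only on $(a-k)s+ks'$. We claim that
$$\lambda_0=0\ \Longrightarrow\ \lambda_s=0\ \text{ for all } s<\delta. \tag{4}$$
Otherwise take the least $s$ with $\lambda_s\neq0$. If $s+a-1\le\delta$, then $\lambda_s^a=\lambda_{s-1}^{a-1}\lambda_{s+a-1}=0$. If not, then $s\geq a-1$ and $\lambda_s^a=\lambda_{s+1}^{a-1}\lambda_{s-a+1}=0$. Both are contradictions.

If $\lambda_0\ne0$, we can cancel in $\lambda_0^{a-k}\lambda_{\delta/k}^k=\lambda_0^{a-1}\lambda_\delta$. Together with (4), this shows that $\mathfrak a$ vanishes at $\lambda$. By (3), $\varphi$ is evaluation at $\lambda$ on all of $\operatorname{Sym}^aU$.

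The equations of $A(U)/\mathfrak b$ have degree at most $a$, and $\varphi$ kills their multiples of degree $a$. So they vanish at $\lambda|_U$, which forces $\lambda|_U=0$. By (4), $\lambda$ then vanishes on $U_2,\dots,U_a$ in turn. This contradicts $\lambda(u_0)=1$. ∎

**Theorem 4.3.** There are a frame $(K,\Delta,U)$ and $t_1,\dots,t_n\in U$ such that in $A=A(U)$
$$t_i^{a_i}\equiv\lambda_if_i\pmod{(f_1,\dots,f_{i-1},t_{i+1},\dots,t_n)},\qquad\lambda_i\in K^*,\quad 1\le i\le c. \tag{5}$$
Moreover the monomials $t^\alpha$ are a basis of $\Delta[x]$ as a left $\Delta$-space.

*Proof.* Choose $t_{c+1},\dots,t_n\in S_1$ completing the $f_i$ to a system of parameters. We construct $t_c,\dots,t_1$ in this order. Assume that $\mathfrak b=(f_1,\dots,f_i,t_{i+1},\dots,t_n)$ has finite colength in $A(U)$, and put $a=a_i$.

Apply Lemma 4.2, and write $(K,\Delta,U^+)$ for the new frame. Let $V'$ be the span of the $u^{a-k}v^k$, $u,v\in U_*$, in
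$$B':=A(U^+)/(f_1,\dots,f_{i-1},t_{i+1},\dots,t_n).$$
It contains $f_i$. This element is nonzero in $B'$, since $\dim B'\ge1$ and $\dim B'/(f_i)=0$. The space $V$ of Proposition 3.4 is $V'/Kf_i$.

Take indices $s=1,\dots,\rho$, with $\rho\ge\dim V'$. Assign to each a type $j$, so that each type occurs as often as Proposition 3.4 requires. For an index of type $j$ let $L_s$ be the function field of
$$\{e_j(\theta_1,\dots,\theta_a)=0\}\times\{(\gamma_1,\dots,\gamma_a)\},$$
where $e_j$ is the elementary symmetric function. For $0<j<a$ it is irreducible and linear in each variable, so $L_s$ is purely transcendental. Let $\sigma$ permute the $\theta$'s and the $\gamma$'s cyclically, and put $\theta^{(s)}:=\theta_1+\varepsilon_s\gamma_1$. The form
$$\operatorname{Nm}(u+\theta^{(s)}v)=\sum_ke_k(\theta+\varepsilon_s\gamma)\,u^{a-k}v^k$$
has type $j$, distinct roots, and no zero coefficient.

Let $a'$ be the largest divisor of $a$ which is nonzero in $\Bbbk$. If $a'>1$, take also for each $s\ge2$ a new variable $\vartheta_s$, on which $\sigma$ acts by a primitive $a'$-th root of unity.

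Repeated use of Lemma 3.1 gives a field $K_1$ and cyclic algebras over it for all these data, with parameters $b_s$ and $b'_s$. Their tensor product with $\Delta$ is a division algebra $\Delta_1$.

The roots we shall adjoin satisfy
$$w_s^a=b_s\operatorname{Nm}(u_s+\theta^{(s)}v_s),\qquad z_1=w_1,$$
$$z_s^{a'}=b'_s\operatorname{Nm}(z_{s-1}+\vartheta_sw_s)=b_s'\big(z_{s-1}^{a'}-(-\vartheta_s)^{a'}w_s^{a'}\big).$$
If $a'=1$ we simply put $z_s=z_{s-1}+w_s$. Since $a/a'$ is 1 or a power of the characteristic, these relations give
$$z_\rho^a=\sum_s\Phi_s,\qquad\Phi_s:=C_s\operatorname{Nm}(u_s+\theta^{(s)}v_s),$$
with constants $C_s\in K_1^*$ which do not depend on the $u_s,v_s$.

Apply Proposition 3.4 to these $\Phi_s$ and to $\Delta_1$. Let $(u_s,v_s)_s$ be the generic point of $Y$. Over its field $\Delta_1$ is still a division algebra, so we can adjoin all the roots. Put $t_i:=z_\rho$. By Lemma 4.1.ii and the equations of $Y$, (5) holds with some function $\lambda_i$ on $Y$.

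We check that $\lambda_i\neq0$. Over an algebraic closure, the values of each $\Phi_s$ form a cone. This cone spans $V'$, because no coefficient of $\Phi_s$ is zero. So we can choose a basis of $V'$ with one vector in each of the first $\dim V'$ cones, and solve $\sum\Phi_s=f_i$. Thus $\lambda_i$ takes the value 1 on the irreducible variety $Y$.

By (5) and Lemma 4.1.i, $(f_1,\dots,f_{i-1},t_i,\dots,t_n)$ has finite colength in the new ring. The earlier congruences persist, and the induction continues.

At the end $A$ is finite over $K[t]$. By right multiplication $\Delta[x]$ is an $A$-module, and it is finite and free over $K[x]$. So it is Cohen–Macaulay of dimension $n$, hence free over $K[t]$. Its Hilbert series shows that it is generated in degree 0. ∎

## 5. Comparisons between monomial and homogeneous submodules.

**Proposition 5.1.** Let $(f_1,\dots,f_c)F\subseteq N\subseteq N'\subseteq F$ be graded submodules. There are monomial submodules $PF\subseteq N_*\subseteq N'_*$ such that, for all $0\le r\le c$,
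$$((f_1,\dots,f_r),N,N')\preceq(P_r,N_*,N'_*).$$

*Proof.* Take $A$ and $t$ from Theorem 4.3, and put $M=\Delta[x]$. By (5) there are homogeneous $C_{ik}\in A$ such that the elements
$$g_i:=t_i^{a_i}-\sum_{k>i}C_{ik}t_k$$
satisfy $(g_1,\dots,g_r)A=(f_1,\dots,f_r)A$ for every $r$.

Give the $t_i$ increasing positive weights $\omega_i$, with $\omega_k>a_i\omega_i$ for $i\le c$ and $k>i$. Give weights to the ${\bf e}_k$ too, so that the monomials $t^\alpha{\bf e}_k$ have distinct weights. Filter $F\otimes_SM$ by the left $\Delta$-spans of the monomials of weight at least a given number. Each such span is a sum of subspaces $Mt^\alpha{\bf e}_k$. Since $A$ commutes with the $t_i$, the filtration is stable under $A$.

The submodule $N\otimes_SM$ is stable under $\Delta$ on the left and under the $t_i$ on the right. As $\Delta$ is a division ring, its associated graded module is $\Delta\otimes_\Bbbk N_*$, where $N_*$ is a monomial submodule (we rename $t_i$ as $x_i$). It has the Hilbert function of $N$. It contains $PF$, because the term of least weight of $g_i{\bf e}_k$ is $t_i^{a_i}{\bf e}_k$. Define $N'_*$ in the same way.

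Fix $r$ and write $(g)=(g_1,\dots,g_r)$. Consider the complex
$$\mathbb T:=M/(g)M\,\langle X_1,\dots,X_n;\,Y_1,\dots,Y_r\rangle,$$
$$\partial X_i=t_i,\qquad\partial Y_i=t_i^{a_i-1}X_i-\sum_{k>i}C_{ik}X_k .$$
The $X_i$ are exterior variables and the $Y_i$ are divided power variables, of internal degrees $1$ and $a_i$.

To compute its homology, let $\mathcal P$ be the polynomial ring over $K$ on symbols $t_i,C_{ik}$. The sequences $t$ and $g$ are regular both on $\mathcal P$ and on $M$. By Tate's theorem for two nested ideals generated by regular sequences [T, Theorem 4], the same formulas give a free resolution of $\mathcal P/(t)$ over $\mathcal P/(g)$. Hence
$$H(\mathbb T)=\operatorname{Tor}^{\mathcal P/(g)}(\mathcal P/(t),M/(g)M)=\operatorname{Tor}^{\mathcal P}(\mathcal P/(t),M)=M/(t)M=\Delta .$$

But $M/(g)M=\Delta\otimes_\Bbbk R_r$. So $\mathbb T$ is a free $R_r$-resolution of $\Delta$, which is a direct sum of copies of $\Bbbk$ in degree 0. Its maps are left $\Delta$-linear. Therefore
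$$\dim_\Delta H_q\big((N'/N)\otimes_{R_r}\mathbb T\big)_d=\beta^{R_r}_{q,d}(N'/N).$$

Filter this last complex, giving $X_i$ the weight $\omega_i$ and $Y_i$ the weight $a_i\omega_i$. The terms $C_{ik}X_k$ strictly raise the weight, since $C_{ik}$ preserves the filtration and $\omega_k>a_i\omega_i$. So the associated graded complex is $\Delta\otimes_\Bbbk(N'_*/N_*)$ tensored with Tate's resolution of $\Bbbk$ over $Q_r$. Its homology has $\Delta$-dimensions $\beta^{Q_r}_{q,d}(N'_*/N_*)$.

In each internal degree the complexes are finite-dimensional over $\Delta$, and passing to the associated graded complex does not decrease homology. ∎

## 6. Upper bounds for Betti numbers.

**Theorem 6.1.** Let $\Bbbk$ be any field, and let $f_1,\dots,f_c\in S$ be a regular sequence of degrees $2\le a_1\le\dots\le a_c$. Let $(f_1,\dots,f_c)F\subseteq N\subseteq N'\subseteq F$ be graded submodules. Then $N^{\bf L}\subseteq N'^{\bf L}$ exist, and for all $q$, $d$ and $0\le r\le c$
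$$\beta_{q,d}^{S/(f_1,\dots,f_r)}(N'/N)\ \le\ \beta_{q,d}^{S/(x_1^{a_1},\dots,x_r^{a_r})}(N'^{\bf L}/N^{\bf L}).$$

*Proof.* Apply Proposition 5.1 and then Theorem 2.1.i. ∎

**Remark.** With $r=c$ and $N'=F$ this bounds the resolution of every finitely generated graded module over a complete intersection. The bound depends only on the Hilbert function, the degrees of the generators, and the $a_i$. It is attained for all $q,d,r$ at once by $f_i=x_i^{a_i}$ and $N=N^{\bf L}$.

**Theorem 6.2.** Let $\Bbbk$ be any field, and let $P\subseteq J\subseteq I\subseteq I'\subseteq S$ be homogeneous ideals with $J\neq S$. Then for all $q,d$
$$\beta^{S/J}_{q,d}(I'/I)\le\beta^{S/J^{\bf L}}_{q,d}(I'^{\bf L}/I^{\bf L}).$$
In particular $\beta^{S/J}_{q,d}(\Bbbk)\le\beta^{S/J^{\bf L}}_{q,d}(\Bbbk)$.

*Proof.* Apply Lemma 1.1.i and then Theorem 2.1.ii. ∎

**Remark.** For $c=0$ the ring $S/J$ is an arbitrary standard graded algebra; this case can also be obtained by applying the method of [P] to the three ideals together. We do not know whether Theorem 6.2 holds when $J$ contains an arbitrary regular sequence in place of $P$. Theorem 6.1 gives this when $J$ is generated by the sequence.

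For quadrics the bounds have a formula of Eliahou–Kervaire type (compare [G-H-P]). For a monomial $u$ let $m(u)$ be the largest index of a variable dividing it. Put $s(u):=m(u)$ if $m(u)\le c$, and $s(u):=m(u)-1$ otherwise.

**Corollary 6.3.** Let $f_1,\dots,f_c$ be a regular sequence of quadrics in a proper homogeneous ideal $I$. Then, coefficientwise,
$$\sum_q\beta^{R_c}_{q,q+d}(IR_c)\,z^q\ \le\ \sum_u\frac{(1+z)^{s(u)}}{(1-z^2)^{\min(s(u),c)}},$$
where $u$ runs over the minimal monomial generators of $I^{\bf L}$ of degree $d$ outside $P$. The bound is sharp.

*Proof.* Order the generators of $I^{\bf L}/P$ by increasing degree and then by decreasing lexicographic order. In $Q_c$, the colon of the preceding generators by $u$ is $(x_1,\dots,x_{s(u)})$. The quotient of $Q_c$ by this ideal has a linear resolution, and its Poincaré series is the displayed summand. The successive mapping cones are minimal, because the degrees of the generators do not decrease. So the right side gives the Betti numbers of $I^{\bf L}/P$ over $Q_c$. Apply Theorem 6.1 with $F=S$, $N=(f_1,\dots,f_c)$ and $N'=I$. ∎
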